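\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{theorem}

\title{\bf Deformation classes of Dirac structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TM}{\mathbb{T}M}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hs}{\widehat{\sigma}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theorembodyfont{\rm}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill}$\square$\\}}
\numberwithin{equation}{section}

\begin{document}
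\maketitle

\begin{abstract}
We classify, up to deformation, the Dirac structures with even-dimensional leaves on a closed manifold $M$ of dimension at least seven. Two of them are joined by a smooth path of Dirac structures if and only if they are homotopic as lagrangian subbundles of $TM\oplus T^*M$. The deformation classes are in bijection with the connected components of the gauge group of special orthogonal automorphisms of $TM$. No assumption is made on the singularities of the structures.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the global classification of Dirac structures \cite{Cou}. For structures with even-dimensional leaves on closed manifolds of dimension at least seven, we show that the classification up to deformation reduces entirely to homotopy theory.

Our motivation comes from moment maps. In response to Weinstein's request for a common framework for their many versions \cite{We2}, Bursztyn and Crainic \cite{BC} regard every Dirac manifold as the target of a moment map theory. They obtain the known targets from Manin pairs, and the choices in their construction alter the result only by gauge transformations. One would then like to know how many essentially different Dirac structures a given manifold carries. Up to isomorphism this question contains the classification of Poisson structures, and hence of Lie algebras. Up to deformation it may have an answer.

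Call two Dirac structures \textbf{deformation equivalent} if they are joined by a smooth path of Dirac structures. All Poisson structures are equivalent in this sense, by scaling. For general Dirac structures there is an obvious invariant, the homotopy class of the underlying lagrangian subbundle, or \emph{almost Dirac structure}. A metric identifies almost Dirac structures with sections of the bundle of groups $\mathrm{O}(TM)$ \cite{Cou,AM}. The sections of $\mathrm{SO}(TM)$ correspond to the \textbf{even} structures, those whose projections to $TM$ have even dimension. Poisson structures and their gauge transforms are even. So are the structures on $D/G$ studied in \cite{BC}, because the dressing action has a fixed point. We prove that the obvious invariant is complete.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\ge 7$.
\begin{enumerate}
\item[a)] Two even Dirac structures on $M$ are deformation equivalent if and only if they are homotopic as almost Dirac structures.
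\item[b)] Every even almost Dirac structure on $M$ is homotopic to a Dirac structure.
\end{enumerate}
Hence the deformation classes of even Dirac structures are in bijection with $\pi_0\,\Gamma(\mathrm{SO}(TM))$.
\end{theorem}

The main assertion is a). Its proof needs a relative form of b), so the two are established together. The Dirac structures in a) are arbitrary smooth ones. They are untwisted, or equivalently twisted by an exact $3$-form. We do not treat odd structures, non-exact twists or dimensions below seven; see Remark~\ref{rem:limits}.

For orientable surfaces, where every almost Dirac structure is integrable, Scott \cite{Sc} found that the even deformation classes are given by $H^1(M;\mathbb Z)$. In higher dimensions small deformations are governed by a Maurer--Cartan equation \cite{LWX}, and the existence of integrable complements is obstructed \cite{ARZ}. The $h$-principles for regular and log-symplectic Poisson structures in \cite{FF,FMM} concern open manifolds. For regular foliations the analogue of b) is false, by Bott's vanishing theorem \cite{Bo}, and Thurston's theory \cite{Th} requires a Haefliger structure as input. Dirac structures escape these restrictions because their leaves may change dimension.

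The proof starts from the fact that multiplying covectors by $e^t$ preserves integrability. As $t\to\infty$ this drives a Dirac structure $L$ to $T^*M$, except where the kernel $L\cap TM$ is nonzero. We combine the scaling with flows and gauge transformations, handle by handle along the strata of the kernel, so that it converges smoothly. The limit forgets the singularities of $L$. Two structures whose kernel strata can be matched have the same limit near those strata. A general homotopy changes the strata, and we bridge these changes by a finite chain of auxiliary Dirac structures.

Several ideas are borrowed. Cavalcanti and M\u{a}rcu\c{t} \cite{CM} switch off Poisson structures by flowing along a Liouville field and compressing the resulting cylinder. Our handles are modelled on Weinstein's \cite{We1}, and the strata are those of Miller's filtration of the orthogonal group \cite{Mi}. We use convex integration as McDuff does for closed forms of maximal rank \cite{McD}, and we use Wilson's plugs \cite{Wi}. Lemma~\ref{lem:ranktwo} is a variant of the elementary part of Thurston's theorem on $2$-plane fields \cite{Th}.

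Section~\ref{sec:formal} contains the linear algebra. Section~\ref{sec:models} introduces Liouville models and formulates a relative version of the theorem, to be proved by induction on the size of the kernel. The inductive step occupies Section~\ref{sec:handles} and the initial case Section~\ref{sec:zero}. In Section~\ref{sec:class} we deduce the theorem and give examples. The tools from differential topology are stated in the Appendix.

\medskip
\noindent{\bf Notation:} We write $\TM=TM\oplus T^*M$, and $T^\circ$ for the annihilator of $T\subset TM$. From now on all almost Dirac structures are even. A family converges \emph{exponentially} as $t\to\infty$ if each derivative of its difference from the limit is $O(e^{-ct})$ for some $c>0$.

\section{Dirac structures and formal structures}\label{sec:formal}

\subsection{Basic operations}

For a constant $a>0$, a $2$-form $B$ and an almost Dirac structure $\Lambda$, put
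\[
a\Lambda=\{(X,a\xi)\mid (X,\xi)\in\Lambda\},\qquad
e^B\Lambda=\{(X,\xi+i_XB)\mid (X,\xi)\in\Lambda\}.
\]
Scalings, gauge transformations by exact forms and isotopies take a Dirac structure to a deformation equivalent one.

The projection of $\Lambda_p$ to $T_pM$ carries a skew form whose kernel is $\ker\Lambda_p=\Lambda_p\cap T_pM$. The transformation $e^B$ preserves the projection and adds $B$ to the form. For a Dirac structure the projection is the tangent space to the leaf.

If $K$ is a two-dimensional foliation, every even almost Dirac structure projecting into $K$ is integrable. Indeed, it is locally given by a leafwise $2$-form or by a bivector field tangent to $K$.

\subsection{The defect}

\begin{definition}
A \textbf{formal structure} is an almost Dirac structure $\Lambda$ together with a $1$-form $\mu$. Its \textbf{defect} at $p$ is $\delta(p)=\dim\ker\Lambda_p$, except that $\delta(p)=0$ if $\ker\Lambda_p$ is two-dimensional and $\mu$ does not vanish on it. A \textbf{regauging} replaces $\Lambda$ by $e^B\Lambda$, for any $2$-form $B$, and $\mu$ by any $1$-form.
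\end{definition}

We usually omit $\mu$ from the notation. The defect is even and upper semicontinuous.

A plane field $T\subset TM$ is a \textbf{Poisson plane} for $\Lambda$ if $\Lambda\cap(T\oplus T^\circ)=0$. This condition is open, and it is unaffected by $2$-forms that vanish on $T$. At a point, every complement of $\ker\Lambda$ is a Poisson plane.

Let $T$ have codimension $m\ge2$, and choose a complement $E$. The structures admitting $T$ as a Poisson plane form an affine space. They are given by
\begin{equation}\label{eq:chart}
\Lambda=\{(\pi^\sharp\xi+e+Ae,\ \xi-A^*\xi+i_e\sigma)\mid \xi\in T^*,\ e\in E\},
\end{equation}
with $\pi\in\wedge^2T$, $A\in\mathrm{Hom}(E,T)$ and $\sigma\in\wedge^2E^*$. Let $K\cong TM/T$ be the graph of $A$. Then $\ker\Lambda$ is the kernel of $\sigma$ on $K$. Define
\[
\hs=\sigma\quad\text{if } m\ge4,\qquad \hs=(\sigma,\mu|_K)\quad\text{if } m=2 .
\]
This is a section of a bundle of rank $d_m$, where $d_2=3$ and $d_m=m(m-1)/2$ for $m\ge4$. In all cases
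\begin{equation}\label{eq:room}
d_m\ge m+1 .
\end{equation}
We have $\delta\le m$, with equality exactly on the zero set of $\hs$. Regauging by a section of $\wedge^2T^\circ$, and adding a section of $T^\circ$ to $\mu$, changes $\hs$ arbitrarily and keeps $T$ and $K$. By transversality, after a generic regauging the set $\{\delta=m\}$ is a submanifold of codimension $d_m$, and the same holds in families.

The freedom to prescribe $\hs$ gives two operations on an open set $V$ on which Poisson planes of codimension $m$ are given. Both apply to compact families.
\begin{enumerate}
\item[(R1)] A homotopy of pairs $(\Lambda,T)$ on $V$ can be cut off, by letting its parameter depend on the point, and then regauged so that $\hs$ changes by parallel transport. The set $\{\delta=m\}$ stays fixed during the resulting homotopy.
\item[(R2)] By regauging, the set $\{\delta=m\}$ can be moved along any isotopy compactly supported in $V$.
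\end{enumerate}

\section{Liouville models}\label{sec:models}

\subsection{Models and extensions}

A vector field $Z$ with flow $\phi_t$ and a $1$-form $\lambda$ define a \textbf{Liouville flow} on Dirac structures,
\[
\Phi_tL=e^{d\beta_t}\big(e^t\,\phi_{t*}L\big),\qquad
\beta_t=\int_0^te^\theta\phi_{\theta*}\lambda\,d\theta .
\]
Its conjugate by $e^{d\beta}$ is the Liouville flow of $(Z,\lambda+\Lie_Z\beta-\beta)$.

\begin{definition}
A \textbf{model} consists of a compact domain $N\subset M$ with smooth boundary $S$, and, on a neighbourhood of $N$, a Liouville flow and a Dirac structure $L_\infty$ fixed by it. We require that $Z$ point outwards along $S$, that it be nowhere tangent to the leaves of $L_\infty$ along $S$, and that $\lambda=0$ near $S$.

An \textbf{extension} of the model is a Dirac structure $L$ on $M$ such that $L_t=\Phi_tL$ converges exponentially to $L_\infty$ near $N$.
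\end{definition}

The definition makes sense because backward orbits stay in $N$. We allow $N=\emptyset$, in which case every Dirac structure is an extension. We put $W=M\setminus\inte N$, and we use a collar coordinate $\tau$ with $S=\{\tau=0\}$ and $Z=\partial_\tau$.

An extension defines a Dirac structure $\hL$ on the manifold with a cylindrical end $\hW=W\cup (S\times(-\infty,0])$. It equals $L$ on $W$, and
\[
\hL(p,\tau)=e^{\tau}L_{-\tau}(p,0)\qquad(\tau\le0),
\]
where tangent spaces are identified by translation. Near each level it is a scaled translate of some $L_t$, so it is smooth and integrable.

Cut $\hW$ at $\tau=-t$ and glue in $N$. The result is a copy of $M$ carrying the Dirac structure
\begin{equation}\label{eq:restart}
L^{(t)}=L_t\ \text{ on }N,\qquad L^{(t)}=e^t\hL\ \text{ on }\{\tau\ge-t\}.
\end{equation}
It is again an extension, deformation equivalent to $L$. We call the passage from $L$ to $L^{(t)}$ a \textbf{restart}.

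\subsection{Shadows and links}

On the end of $\hW$, the almost Dirac structure $e^{-\tau}\hL$ converges exponentially to $L_\infty|_S$. Compress the end into a collar of $S$ in $W$, identifying tangent spaces by translation. We obtain an almost Dirac structure $L^\flat$ on $M$, the \textbf{shadow} of $L$. It equals $L_\infty$ on $N$, runs through the structures $L_t|_S$ across the collar, and equals $L$ beyond it.

A different compression, or a restart, changes $L^\flat$ only by a reparametrization of the collar and a pointwise scaling. These preserve the defect and carry regaugings to regaugings, so we do not distinguish the resulting shadows. If $L=L_\infty$ near $N$, we may take $L^\flat=L$.

A formal structure \textbf{over the model} is a formal structure $\Lambda$ on $M$ together with a $2$-form $B$ such that $\Lambda=e^BL_\infty$ on $N$. It has \textbf{level} $m$ if $\delta\le m$ on $W$. For $m\ge2$ we then put
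\[
Y(\Lambda)=\{p\in W\mid \delta(p)=m\}.
\]
We call $\Lambda$ \textbf{tame} if $Y(\Lambda)$ is a product near $S$ and is a submanifold of codimension $d_m$ away from finitely many interior points. The collar used for shadows will always be so thin that $Y(\Lambda)$ is a product on it.

\begin{definition}
Let $\Lambda$ be a formal structure of level $m$ over the model. An extension $L$ \textbf{belongs to} $\Lambda$ if some regauging of $L^\flat$ is homotopic to $\Lambda$ through formal structures $\Lambda^r$ of level $m$ over the model. It is \textbf{linked to} $\Lambda$ if, moreover, $Y(\Lambda^r)$ can be taken independent of $r$. Such a homotopy is a \textbf{link}.
\end{definition}

\begin{lemma}\label{lem:links}
\begin{enumerate}
\item[i)] In both parts of the definition the homotopy can be taken constant on $N$.
\item[ii)] If $L$ is linked to $\Lambda$, it is linked to every sufficiently $C^0$-close formal structure that agrees with $\Lambda$ on $N$.
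\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda^0$ be the regauged shadow and $\Lambda^1=\Lambda$.

For i), take a function $\chi$ equal to $1$ on $N$ and supported in $N$ together with a thin collar. Replace $\Lambda^r(p)$ by $\Lambda^{r+(1-r)\chi(p)}(p)$. This preserves the level, and for a link it preserves $Y$. On the collar the new $\Lambda^0$ is as close as we wish to a regauging of $L^\flat$, since the two agree along $S$ for each value of the parameter. A small correction makes it equal to one. For a link we apply (R1) to this correction near $Y$.

For ii), choose Poisson planes for all $\Lambda^r$ on a neighbourhood $V$ of $Y$. Append to the link a short path from $\Lambda$ to the nearby structure $\Lambda'$. The new homotopy has Poisson planes on $V$, and $\delta<m$ on $W$ outside a compact set $V_0\subset V$. Take $\chi$ equal to $1$ on $V_0$ and supported in $V$. Regauge so that $\hs^r$ is replaced by the parallel transport of $\hs^{r+(1-r)\chi}$. The zero set in $W$ is then $Y(\Lambda')$ for all $r$.
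\end{proof}

We shall often \textbf{adjust} a model. This means adding a thin collar to $N$, and then applying to the model and to its extensions a gauge transformation $e^{d\beta}$. Here $\beta$ vanishes near the old $N$ and equals $e^\tau\gamma$, with $\gamma\in\Omega^1(S)$, near the new boundary. There $\Lie_Z\beta=\beta$, so the result is a model. Formal structures, homotopies and links carry over after small corrections on the added collar, as in the proof of i). Nothing changes near the old $N$.

\subsection{The inductive statement}

\begin{proposition}\label{prop:main}
Let $m\ge0$ be even, with $n-m\ge3$. Let $\Lambda$ be a formal structure of level $m$ over a model.
\begin{enumerate}
\item[a)] Any two extensions belonging to $\Lambda$ are deformation equivalent.
\item[b)] Some extension belonging to $\Lambda$ equals $L_\infty$ near $N$.
\end{enumerate}
\end{proposition}

The deformation in a) is not required to be constant on $N$.

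\section{Attaching handles}\label{sec:handles}

In this section $m\ge2$ and $n-m\ge3$.

\subsection{The flow in a box}

A vector field on a compact manifold with corners $Q$ is \textbf{slow} if, along orbit segments contained in $Q$, every derivative of its time-$t$ map is $O(e^{\eta|t|})$ for every $\eta>0$.

Let $Z_Q$ be slow and nowhere zero, pointing inwards along a face $\partial_-Q$ and outwards along the other faces. On the \textbf{box} $Q\times D^m$, with coordinates $k$ on $D^m$, consider the Liouville flow of
\[
Z=Z_Q+\sum k_i\partial_{k_i},\qquad\lambda=0 .
\]
Let $\F$ be the plane field tangent to the slices $Q\times\{k\}$. We call $\partial_-Q\times D^m$ the entrance.

\begin{lemma}\label{lem:box}
Let $L_\infty$ be an invariant Dirac structure near the entrance, with Poisson plane $\F$, whose leaves are nowhere tangent to $Z$.
\begin{enumerate}
\item[i)] $L_\infty$ extends to a Dirac structure $L'_\infty$ on the box with the same three properties.
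\item[ii)] Let $L_t$, $t\ge0$, evolve by the flow. Suppose that $\F$ is a Poisson plane for $L_0$ on the box and for all $L_t$ near the entrance, and that $L_t\to L_\infty$ exponentially near the entrance. Then $\F$ is a Poisson plane for all $L_t$ on the box, and $L_t\to L'_\infty$ exponentially.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow preserves $\F$. In the chart \eqref{eq:chart}, with $E$ tangent to $D^m$, the map $\Phi_\theta$ transports $(\pi,A,\sigma)$ by the flow of $Z_Q$, evaluates the coefficients at $e^{-\theta}k$, and multiplies each of the three tensors by $e^{-\theta}$. For $\pi$ this factor comes from the scaling, for $A$ from the expansion of $D^m$, and for $\sigma$ it is $e^{\theta}e^{-2\theta}$.

For $p\in Q$ let $\theta(p)\in[0,\infty]$ be the time at which the backward orbit reaches $\partial_-Q$. Where it is finite, $\theta$ is smooth and its derivatives grow subexponentially in $\theta$. It tends to infinity at the frontier of that open set.

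Define $L'_\infty$ by the flow where $\theta<\infty$, and by $\pi=A=\sigma=0$ elsewhere. Every derivative of the three tensors is $O(e^{-\theta/2})$, so $L'_\infty$ is smooth. It is integrable on a dense set, hence everywhere. Where $\theta<\infty$, the field $Z$ is not tangent to the leaves, by invariance. Elsewhere the leaves are the discs $D^m$, and $Z_Q\ne0$. This proves i).

In ii), $L_t$ is obtained at a point with $\theta\le t$ by applying $\Phi_\theta$ to $L_{t-\theta}$ at the entrance. There each derivative of $L_t-L'_\infty$ is $O(e^{-\theta/2}e^{-c(t-\theta)})$. At a point with $\theta>t$ it is obtained by applying $\Phi_t$ to $L_0$, and the tensors of both $L_t$ and $L'_\infty$ are $O(e^{-t/2})$.
\end{proof}

The limit in ii) does not depend on $L_0$. This is how the singularities of a Dirac structure are forgotten.

\subsection{The handle lemma}

Let $\Lambda$ be tame of level $m$, with $Y=Y(\Lambda)\neq\emptyset$. If $Y$ has no singular points, fix a handle decomposition of $Y$ relative to $Y\cap S$. We say that a tame structure over a larger model is \textbf{simpler} if its locus has fewer singular points or, in the nonsingular case, is again nonsingular and has a decomposition with fewer handles.

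\begin{lemma}\label{lem:handle}
Let finitely many extensions linked to $\Lambda$ be given, possibly none. There are a model on a domain $N'\supset N$, equal to the given one near $N$, and a simpler tame structure $\Lambda'$ of level $m$ over it, with the following properties.
\begin{enumerate}
\item[i)] $\Lambda$ is homotopic to $\Lambda'$, relative to $N$, through structures of level $m$ over $N$ whose loci move by an isotopy fixed near $N$.
\item[ii)] Each given extension is deformation equivalent to an extension of the new model linked to $\Lambda'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first add a thin collar to $N$, keeping the notation. Everything below is supported away from the original domain. Each modification of $\Lambda$ is made by (R1) or (R2), which will give i).

\emph{Step 1: the chart.} Let $D$ be a singular point of $Y$ if there is one, and otherwise the core of the first handle. By \eqref{eq:room}, $j=\dim D\le n-m-1$, so
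\[
\ell=n-m-j\ge1 .
\]
Choose a tubular chart $D\times\R^\ell\times\R^m$, with normal coordinates $(y,k)$, which is a product along the collar. In the nonsingular case we arrange that
\[
Y=D\times P\times P'
\]
in this chart, for linear subspaces $P\subset\{y_1=0\}$ and $P'\subset\R^m$. Let $\F$ be tangent to the slices $k=\mathrm{const}$.

Fix a contractible neighbourhood $V$ of $D$ on which $\Lambda$ and all the given links have Poisson planes of codimension $m$. Whenever the chart is moved by an isotopy in $V$, we move $Y$ with it by (R2), simultaneously in $\Lambda$ and in the links.

\emph{Step 2: aligning the model.} Along $\partial D$ the kernel of $\Lambda$ is tangent to the leaves of $L_\infty$, so it does not contain $Z$. We may therefore take the Poisson plane $T$ of $\Lambda$ to contain $Z$ near $\partial D$.

Frames of $\F^\circ$ and $T^\circ$ along $D$ are two sections of a bundle whose fibre is the Stiefel manifold $V_m(\R^n)$. Over $\partial D$ they lie in the subbundle of frames annihilating $Z$, with fibre $V_m(\R^{n-1})$. Since $j\le n-m-1$,
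\[
\pi_{j-1}V_m(\R^{n-1})=0,\qquad \pi_jV_m(\R^n)=0 .
\]
Hence $\F$ is homotopic to $T$ through plane fields $T_r$ that contain $Z$ near $\partial D$.

Apply (H2) of Appendix~\ref{app:h} in $S$ to the submanifold $X=\partial D\times\R^\ell$, its core $\partial D$, and the homotopy $T_r\cap TS$. Extend the resulting isotopy as a product near $S$, and move the chart by it. Now $\F$ is as close as we wish to $T$ along $\partial D$. Pulling back $T_r$ by the isotopy shows that $\F$ and $T$ are homotopic along $D$ through planes that stay close to $T$ on $\partial D$.

Write the restriction of $B$ to $X\times\R$, at $\tau=0$, as $d\tau\wedge\gamma_0+\beta_0$. By (H1), after moving the chart within the slice, there is a $1$-form $\gamma$ with $(\gamma,d\gamma)$ close to $(\gamma_0,\beta_0)$ near $\partial D$. Extend $\gamma$ to $S$ and adjust the model by $e^\tau\gamma$. We now have $\Lambda=e^BL_\infty$ with $B|_\F$ small near $\partial D$. So $\F$ is a Poisson plane there for all $e^{sB}L_\infty$, $0\le s\le1$.

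The structures with a given Poisson plane form an affine space. The homotopy from $T$ to $\F$ therefore lifts to a homotopy of $\Lambda$ near $D$, constant on $N$. By (R1) we may assume that $\F$ is a Poisson plane for $\Lambda$ along $D$. The given extensions remain linked to $\Lambda$.

\emph{Step 3: aligning an extension.} Let $L$ be one of the given extensions, and $\Lambda^r$ a link constant on $N$. Along $D$ the kernels of the $\Lambda^r$ have dimension $m$. Choose complements $T^r$ with $T^1=\F$, and with $T^r=\F$ for all $r$ on a neighbourhood of $\partial D$.

After a restart we may assume two things. First, along $D$ the shadow differs from $L$ only inside this neighbourhood. Second, all $L_t$ are so close to $L_\infty$ that $\F$ is a Poisson plane for them near $\partial D$.

Apply the relative form of (H2) to the slice $D\times\R^\ell$ and the homotopy $T^r$. We obtain an isotopy $h_r$, supported in $V$ away from $N$, with $h_1=\mathrm{id}$, such that $\F$ is a Poisson plane for $h_r^*\Lambda^r$ along $D$. Replace the link by $h_r^*\Lambda^r$ and $L$ by $h_0^*L$.

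Write $\Lambda^0=e^{B'}L^\flat$. The form $B'|_\F$ is already small near $\partial D$. By the relative form of (H1), a further isotopy along the slice and an exact gauge transformation of $L$, both supported away from $N$, make it small along all of $D$. Finally restore $Y$ by (R2), using Poisson planes equal to $\F$ near $D$.

The new $L$ is an extension, deformation equivalent to the old one and linked to $\Lambda$. On some neighbourhood $V'$ of $D$, the field $\F$ is a Poisson plane for all $\Lambda^r$ and all $e^{sB'}L^\flat$, $0\le s\le1$. We do this for each given extension, and take $V'$ common to all.

\emph{Step 4: the box.} Prolong $D$ slightly into $N$. Shrink the chart, and multiply $(y,k)$ by $e^\tau$ on the collar, so that there
\[
Z=\partial_\tau+\sum y_i\partial_{y_i}+\sum k_i\partial_{k_i}.
\]
By Lemma~\ref{lem:slow} there is a domain $\Omega\subset\{y_1>0\}$, disjoint from $N$, such that $\partial_\tau+\sum y_i\partial_{y_i}$ extends to a slow, nowhere zero field $Z_Q$ on
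\[
Q=(D\times D^\ell)\setminus\inte\Omega .
\]
This field enters through $\partial D\times D^\ell$ and leaves through the other faces.

Let $N'$ be $N\cup(Q\times D^m)$ with its corners rounded, the box being inside $V'$. The field $Z$ points outwards along $\partial N'$. By Lemma~\ref{lem:box}, applied to a slightly larger box, we obtain a model $L'_\infty$ on $N'$, and each $L$ of Step 3 is an extension of it.

\emph{Step 5: the new formal structure.} The shadow of $L$ for the new model agrees with the old one outside $V'$, and has the Poisson plane $\F$ on $V'$, by Lemma~\ref{lem:box}.

Multiply the forms $B$ and $B'$ by a function that vanishes near the box and equals $1$ outside a compact subset of $V'$. By Steps 2 and 3, all the structures involved still lie, over $V'$, in the affine space determined by $\F$. Linear interpolation in that space deforms $\Lambda$ to a structure equal to $L'_\infty$ near the box. It also deforms the link to a homotopy over the new model that starts at a regauging of the new shadow. Restoring $\hs$ as in (R1), we obtain $\Lambda'$ and a link to it.

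The locus of $\Lambda'$ is $Y\setminus\inte N'$. In the nonsingular case $Y$ misses $\Omega\times D^m$, so exactly one handle has been removed. In the singular case the point $D$ has been removed, and we choose $\partial N'$ transverse to $Y$. In both cases (R2) makes the locus a product near $\partial N'$.
\end{proof}

\subsection{The inductive step}

Assume Proposition~\ref{prop:main} at level $m-2$, for all models.

\begin{lemma}\label{lem:linked}
If $\Lambda$ is tame of level $m$, any two extensions linked to $\Lambda$ are deformation equivalent, and there is an extension linked to $\Lambda$ that equals $L_\infty$ near $N$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:handle} until the locus is empty. The final structure $\Lambda'$ has level $m-2$ over the final model, on $N'$. Two given extensions become extensions belonging to $\Lambda'$ at level $m-2$, so they are deformation equivalent.

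By the inductive hypothesis there is also a Dirac structure $L$, equal to the final model near $N'$, which belongs to $\Lambda'$ at level $m-2$. By Lemma~\ref{lem:links} the homotopy may be taken constant on $N'$. It is then a link over $N$. Follow it by the reverse of the homotopies of Lemma~\ref{lem:handle} i), along which the locus moves by an isotopy fixed near $N$. Pulling back by this isotopy gives a link from a structure isotopic to $L$ to $\Lambda$.
\end{proof}

\noindent{\sc Proof of Proposition~\ref{prop:main} at level $m$:}
A generic regauging, followed by (R2) near $S$, makes $\Lambda$ tame. So b) follows from Lemma~\ref{lem:linked}.

Let $L^0$ and $L^1$ belong to $\Lambda$. Regaugings of their shadows are joined by a homotopy $\Lambda_r$ of level $m$, constant on $N$. After regauging, we may assume that the locus is a fixed product near $S$, that its trace in $W\times[0,1]$ is a submanifold, and that $r$ is a Morse function on this trace. Then every $\Lambda_r$ is tame.

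By Lemma~\ref{lem:linked}, the extensions linked to $\Lambda_r$ exist and lie in a single deformation class $\mathcal C(r)$. By Lemma~\ref{lem:links} ii), an extension linked to $\Lambda_r$ is linked to $\Lambda_{r'}$ for $r'$ near $r$. Thus $\mathcal C(r)$ is locally constant, hence constant. Finally, $L^0$ and $L^1$ are linked to $\Lambda_0$ and $\Lambda_1$ by constant homotopies. \hfill$\square$

\section{Structures of level zero}\label{sec:zero}

It remains to prove Proposition~\ref{prop:main} for $m=0$. We degenerate each extension to a Dirac structure whose leaves have dimension at most two outside a neighbourhood of $N$. Such structures are flexible, as we show first.

\subsection{Leaves of dimension at most two}

\begin{lemma}\label{lem:ranktwo}
Let $W'$ be a compact manifold with boundary, and $\Lambda_r$, $r\in[0,1]$, a family of formal structures on it with $\delta=0$. Suppose that near a closed set $C\subset W'\times[0,1]$ containing $\partial W'\times[0,1]$ they are Dirac structures with leaves of dimension at most two. Then the family is homotopic, relative to $C$ and keeping $\delta=0$, to a family of such Dirac structures. The same holds without the parameter.
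\end{lemma}

\begin{proof}
Let $\Sigma\subset W'\times[0,1]$ be the set where the kernel is nonzero. Near $\Sigma$ choose a Poisson plane of codimension two, with $K$ and $\sigma$ as in \eqref{eq:chart}. Near $C$, the field $K$ is tangent to the leaves and so is integrable.

Let $v$, defined up to sign, span $K\cap\ker\mu$, and let $w\in K$ satisfy $\mu(w)=1$. Then $\Sigma$ is the zero set of $\psi=\sigma(v,w)$. Write
\[
[v,w]=\kappa w+e,\qquad \mu(e)=0 .
\]
The class of $e$ modulo $v$ vanishes near $C$. Perturb $\psi$ near the support of this class so that $\Sigma$ contains no arc of $v$ there. By Lemma~\ref{lem:transport}, the equation
\[
[v,z]-\kappa z\equiv-e\pmod v
\]
has a $C^0$-small solution near $\Sigma$, tangent to $W'$ and vanishing near $C$. With $w'=w+z$, the plane field $K'=\langle v,w'\rangle$ is integrable near $\Sigma$ for each $r$.

Let $q\ge0$ be a function that is positive on $\Sigma$ and supported where $K'$ is integrable. The bivector field $q\psi^{-1}w'\wedge v$, defined off $\Sigma$, extends across $\Sigma$ as an almost Dirac structure, given there by a leafwise $2$-form. It projects into $K'$, so it is integrable. Near $C$ we interpolate linearly between this bivector and the given one. Both are tangent to the given leaves, so integrability is preserved.

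Off $\Sigma$ the structures $\Lambda_r$ are graphs of bivectors, equal near $\Sigma$ to $\pi+\psi^{-1}w\wedge v$. The linear homotopy to $q\psi^{-1}w\wedge v$ extends smoothly across $\Sigma$ and does not change the kernel. Moving $w$ to $w'$ completes the required homotopy.
\end{proof}

\subsection{Making the defect vanish genuinely}

Let $\Lambda$ have level zero. Along $S$ we have $Z\notin\ker\Lambda$, so we may arrange $\mu(Z)=0$ without changing $\mu$ on the kernel. Consider pairs $(\gamma,x)$, consisting of a $1$-form and a function on $S$, subject to the condition
\begin{equation}\label{eq:relation}
\big(e^{d\tau\wedge\gamma+d\gamma}L_\infty,\ dx\big)\quad\text{has defect zero along }S .
\end{equation}
The structure $\Lambda$ provides a formal solution.

This open relation is ample. Let $R$ be the tangent space to a leaf and $\omega$ its skew form after the gauge transformation. The defect vanishes exactly when the skew form on the odd-dimensional space $R\oplus\R$, obtained by bordering $\omega$ with $dx$, has a one-dimensional kernel.

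Along a principal subspace with covector $\xi$, we add $\xi\wedge a$ to $d\gamma$ and a multiple of $\xi$ to $dx$. If $\xi|_R=0$, nothing changes. Otherwise we use that $T^*S\to R^*$ is onto, because $Z\notin R$. The bordered form then runs through all extensions of its restriction to a fixed hyperplane. If that restriction is nondegenerate, every extension is allowed. If it has a two-dimensional kernel, the forbidden extensions form an affine subspace of codimension two. If the kernel is larger, no extension is allowed. This proves ampleness.

By (H3), after adjusting the model we may assume that $\Lambda=(L_\infty,dx)$ near $S$, with $x$ independent of $\tau$.

Let $L$ be an extension belonging to $\Lambda$. Far out on the end of $\hW$, the pair $(\hL,dx)$ has defect zero. On the remaining compact part, the regauged shadow is a formal solution of the relation analogous to \eqref{eq:relation} for $(e^{d\gamma}\hL,dx)$. That relation is ample for the same reason. By the relative form of (H3), a compactly supported exact gauge transformation of $\hL$ and an extension of $x$ achieve that
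\[
(\hL,dx)\ \text{ has defect zero on all of }\hW .
\]
After a restart this is an exact gauge transformation of $L$, and $L$ still belongs to $\Lambda$.

Extend $\tau$ smoothly over $W$, and let $\Sigma\subset\hW$ be the set where $\ker\hL\neq0$. Near $\Sigma$ choose a $1$-form $\alpha$, up to sign, with $\alpha\wedge dx\ne0$ on the kernel. Far out on the end we take $\alpha$ pulled back from $S$, which is possible because $Z\notin\ker L_\infty$. Then $T=\ker\alpha\cap\ker dx$ is a Poisson plane. By \eqref{eq:chart}, near $\Sigma$ the structure $e^t\hL$ is spanned by
\begin{equation}\label{eq:normal}
(v,F\,dx),\qquad(w,-F\alpha),\qquad(e^{-u}\pi^\sharp\xi,\xi)\quad\text{for }\xi\in\langle v,w\rangle^\circ .
\end{equation}
Here $u=t+\tau$, the frame $(v,w)$ is dual to $(\alpha,dx)$, $\pi\in\wedge^2T$, and $F=e^u\psi$. The data $v,w,\pi,\psi$ do not depend on $t$, and they converge exponentially on the end to those of $L_\infty$. The objects $\alpha,v,\psi,F$ change sign together, which will not matter.

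A direct substitution shows that gauging by $dg\wedge dx$ has the following effect, with $v$ and $\pi$ unchanged:
\begin{equation}\label{eq:effect}
F\mapsto F+v\cdot g,\qquad w\mapsto w+e^{-u}\pi^\sharp(dg|_T).
\end{equation}
In particular the defect remains zero.

For generic $g$, the new $F$ and its first $n$ derivatives along $v$ have no common zero, by jet transversality. We apply this first to the model, with $g$ of the form $e^\tau$ times a function on $S$, and then to a compact part of $\hW$. We may thus assume that neither $\Sigma$ nor its limit in $S$ contains an arc of $v$. The limit of $v$ has nonzero projection to $S$, since $\alpha(v)=1$.

\subsection{The degeneration}

Call a function of $(p,u)\in\hW\times[0,\infty)$ \textbf{regular} if all its derivatives are bounded, those involving $\partial_u$ are $O(e^{-cu})$, and those involving $\partial_\tau$, taken at fixed $u$, are $O(e^{c\tau})$.

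Away from $\Sigma$, the structure $e^t\hL$ is the graph of a bivector with regular coefficients that tends to zero as $u\to\infty$. Near $\Sigma$ the point $[1:F]\in\R P^1$ is not a regular function. We correct this by a gauge transformation.

Let $h:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ for $s\le0$, to $e^{-1/s}$ for small $s>0$, and to $1$ for $s\ge1$. It satisfies
\begin{equation}\label{eq:flat}
|h^{(i)}|\le C_{i,\eta}\,h^{1-\eta}\qquad\text{for all }i\text{ and all }\eta\in(0,1).
\end{equation}
For small $\rho>0$ put
\[
b=h(\psi^2/\rho^2-1),\qquad q=h(1-4\psi^2/\rho^2).
\]
Thus $b=0$ for $|\psi|\le\rho$, and $q>0$ exactly for $|\psi|<\rho/2$. Let $\chi$ be a cut-off function of $\psi^2$, equal to $1$ for $|\psi|\le2\rho$ and to $0$ for $|\psi|\ge3\rho$. For each $t$, solve
\begin{equation}\label{eq:g}
v\cdot g=-e^u(1-b)\psi+\frac{\chi\psi}{e^{-u/2}+q}
\end{equation}
by Lemma~\ref{lem:transport}. Far out on the end we use flow boxes and cut-off functions pulled back from $S$, so finitely many suffice. The equation holds on $\{|\psi|<c_0\}$, where $c_0$ does not depend on $\rho$. We take $\rho$ much smaller than $c_0$.

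By \eqref{eq:flat}, every derivative of the last term of \eqref{eq:g} is $O(e^{(1/2+\eta)u})$ for all $\eta>0$. The solution is a finite sum of integrals along arcs on which $u$ varies by a bounded amount. Therefore
\[
g=e^ug_0+g_1,
\]
where $g_0$ and $e^{-2u/3}g_1$ are regular. By \eqref{eq:effect}, the new $w$ is regular. For the new $F$ there are three cases.
\begin{itemize}
\item For $|\psi|<\rho$ we have $[1:F]=[e^{-u/2}+q:\psi]$. Both entries are regular, and $(q,\psi)$ is nowhere zero.
\item For $\rho/2<|\psi|<c_0$ we have $F=\psi G$, with $G=e^ub+e^{u/2}\chi\ge e^{u/2}$. By \eqref{eq:flat} and the inequality $e^ub^{1-\eta}\le e^{\eta u}G$, every derivative of $G$ is $O(e^{\eta u}G)$. Hence $1/F$ is regular and tends to zero.
\item For $|\psi|\ge c_0$ we have $e^{-u}F=\psi+O(\rho)+O(e^{-u/3})$. Hence, for large $u$, $1/F$ is again regular and tends to zero.
\end{itemize}
Multiply $g$ by a function of $u$ that vanishes for $u\le1$ and equals $1$ for $u\ge2$. Then $dg\wedge dx$ is an exact form on the glued manifold of \eqref{eq:restart}, vanishing near $N$.

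We now identify all these glued manifolds with $N\cup(S\times[-1,1])\cup W\cong M$. Let $f:[-1,1]\to[0,1]$ be smooth, equal to $1$ near $\pm1$, and zero exactly on $[-\frac12,\frac12]$. Put $f_\eps=f+\eps(1-f)$ and
\[
u(s,\eps)=\int_{-1}^s\frac{ds'}{f_\eps},\qquad
\tau(s,\eps)=-\int_s^1\frac{ds'}{f_\eps},\qquad
t(\eps)=u-\tau .
\]
For small $\eps>0$, let $L[\eps]$ be the Dirac structure $e^{dg\wedge dx}L^{(t(\eps))}$ in these coordinates. It is deformation equivalent to $L$.

\begin{lemma}\label{lem:limit}
The family $L[\eps]$ extends smoothly to $\eps=0$. The limit $L[0]$ has the following properties.
\begin{enumerate}
\item[i)] On $N\cup\{s\le\frac12\}$ it depends only on the model and on the choices made on $S$, and it equals $L_\infty$ near $N$.
\item[ii)] On $\{s\ge-\frac12\}\cup W$ its leaves have dimension at most two.
\item[iii)] $(L[0],dx)$ is homotopic to $\Lambda$ at level zero.
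\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\sqrt{f_\eps}$ are uniformly Lipschitz, since $f_\eps\ge0$ has a bounded second derivative. So $f_\eps$ stays below $4f_\eps(s)$ on an interval of length comparable to $\sqrt{f_\eps(s)}$ on either side of $s$. It follows that
\[
\max_{[-1,s]}f_\eps^{-1}\le C(1+u)^2,\qquad
\max_{[s,1]}f_\eps^{-1}\le C(1+|\tau|)^2 .
\]
Hence each derivative of $u$ in $(s,\eps)$ is bounded by a polynomial in $u$. The same holds for $|\tau|$ and for $t$.

A regular function, composed with $(\tau,u)$, therefore has bounded derivatives of all orders for $\eps>0$, and extends smoothly to $\eps=0$. The same argument applies on $W$, and to $L_{t(\eps)}$ on $N$.

The field $\partial_\tau=f_\eps\partial_s$ is smooth. The forms $\alpha$ and $dx$ involve $d\tau$ only where $\tau$ is bounded, and there $f_\eps$ is bounded below. So all the ingredients of \eqref{eq:normal}, including $[1:F]$, extend smoothly, and $(v,w)$ remains dual to $(\alpha,dx)$. The bivector describing the structure away from $\Sigma$ extends as well. The limit is integrable by continuity.

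At $\eps=0$ we have $\tau=-\infty$ for $s\le\frac12$, which gives i). We have $u=\infty$ for $s\ge-\frac12$ and on $W$. There the limit projects into $\langle v,w\rangle$ near $\Sigma$ and is the cotangent bundle elsewhere, which gives ii).

Finally, $(L[\eps],dx)$ has defect zero outside $\inte N$ for all small $\eps\ge0$. Let $\eps$ depend on the point, being zero on $N$ and a small constant $\eps_0$ outside a thin collar. Switching off $g$ linearly, which keeps the defect zero, we obtain a shadow of $L$ with the form $dx$. This is homotopic to $\Lambda$ at level zero. Letting $\eps_0\to0$ instead, we obtain $L[0]$. This gives iii).
\end{proof}

\noindent{\sc Proof of Proposition~\ref{prop:main} at level zero:}
Let $L^0$ and $L^1$ belong to $\Lambda$. Carry out the construction for both, with the same choices on $S$ and the same $\rho$. The limits $L^0[0]$ and $L^1[0]$ agree on $N\cup\{s\le\frac12\}$, and they are homotopic at level zero relative to $N$. Since $\{s\le\frac12\}$ is a collar, the homotopy can be made constant on $\{s\le\frac14\}$. We also make it stationary near its two ends.

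Apply Lemma~\ref{lem:ranktwo} on $W'=\{s\ge0\}\cup W$, relative to $\partial W'$ and to the ends of the homotopy. It gives a path of Dirac structures from $L^0[0]$ to $L^1[0]$. This proves a).

For b), the construction on $N\cup\{s\le\frac12\}$ uses only the model, so it can be carried out when no extension is given. By homotopy extension over the collar, $\Lambda$ is homotopic at level zero to a formal structure that agrees with the result on $N\cup\{s\le\frac14\}$. Lemma~\ref{lem:ranktwo}, without the parameter, makes it integrable on $W'$. \hfill$\square$

\section{The classification}\label{sec:class}

\subsection{Proof of Theorem \ref{thm:main}}

Take the empty model, for which every Dirac structure is an extension and is its own shadow. Let $m$ be the largest even number with $d_m\le n+1$. Since $n\ge7$, we have $n-m\ge3$. After a generic regauging, any formal structure, and any one-parameter family of them, has defect at most $m$.

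Two homotopic Dirac structures therefore belong to a common formal structure of level $m$. They are deformation equivalent by Proposition~\ref{prop:main} a), and the converse is clear. Part b) of the theorem follows from Proposition~\ref{prop:main} b), because regauging does not change the homotopy class.

Finally, a metric associates with $A\in\mathrm O(TM)$ the lagrangian subspace $\{((1-A)X,(1+A)X)\}$. Its kernel is the $(-1)$-eigenspace of $A$, so it is even exactly when $\det A=1$. \hfill$\square$

\subsection{Consequences and examples}

In this subsection $M$ is closed, of dimension $n\ge7$. The section $A=1$ corresponds to the zero Poisson structure and $A=-1$ to the zero $2$-form.

\begin{corollary}
A Dirac structure on $M$ can be deformed into a Poisson structure if and only if the corresponding section of $\mathrm O(TM)$ is homotopic to the identity.
\end{corollary}

\begin{example}
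If $\omega$ is symplectic, the graphs of $t\omega$, $0\le t\le\infty$, join $TM$ to $T^*M$. If $M$ merely has an orthogonal almost complex structure $J$, the sections $\cos\theta+J\sin\theta$ join $-1$ to $1$. So on every closed almost complex manifold of dimension at least eight, every closed $2$-form can be deformed, through Dirac structures, into the zero Poisson structure. This includes manifolds such as $S^3\times S^5$, which have no symplectic form.
\end{example}

\begin{example}
On a parallelizable manifold the even deformation classes are given by $[M,\mathrm{SO}(n)]$. On $S^7$ they are indexed by $\pi_7(\mathrm{SO}(7))=\mathbb Z$.
\end{example}

\begin{corollary}
Every even Dirac structure on $M$ can be deformed into one all of whose leaves have dimension $d$ with $d(d-1)\le2n$.
\end{corollary}

\begin{proof}
A generic regauging of the given structure has level $m$ with $d_m\le n$. In the proof of Proposition~\ref{prop:main} b), new leaves arise only as discs of dimension at most $m$ in the boxes, and as leaves of dimension at most two in Section~\ref{sec:zero}. Flows and gauge transformations preserve the dimensions of leaves. Now apply Theorem~\ref{thm:main} a).
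\end{proof}

\begin{remark}\label{rem:limits}
The hypotheses enter as follows. For odd structures, kernels of dimension three occur in codimension three, so \eqref{eq:room} fails and the cores of the top handles have no room in their slices. Scaling multiplies a twisting $3$-form by $e^t$, so our deformations are not available when its class is nonzero. The bound $n\ge7$ ensures that the manifolds $Q$ have dimension at least three, as Lemma~\ref{lem:slow} requires. We do not know whether the classification holds without these hypotheses, or whether it extends to the higher homotopy groups of the space of Dirac structures.
\end{remark}

\appendix
\section{Appendix}

\subsection{Three $h$-principles}\label{app:h}

We use the following theorems of Gromov \cite{Gr}, in the form given in \cite[Thms.~3.1.1, 4.4.1 and 18.4.1]{EM}. In the first two, $A$ is a compact submanifold of positive codimension in a manifold $X$.

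\begin{enumerate}
\item[(H1)] \emph{Holonomic approximation.} Let $\gamma_0$ be a $1$-form and $\beta_0$ a $2$-form near $A$. There are an arbitrarily $C^0$-small isotopy $h_r$ of $X$ and a $1$-form $\gamma$ near $h_1(A)$ such that $(\gamma,d\gamma)$ is arbitrarily $C^0$-close to $(\gamma_0,\beta_0)$.

\item[(H2)] \emph{Tangential homotopies.} Let $X$ be a submanifold of $X'$, and $G_r$ a homotopy of plane fields along $X$ with $G_0=TX$. There is an arbitrarily $C^0$-small isotopy $h_r$ of $X'$, supported near $A$, such that $dh_r(TX)$ is arbitrarily close to $G_r$ along $A$.

\item[(H3)] \emph{Convex integration.} Consider an open first-order differential relation for sections of a vector bundle. Suppose that it is ample: in each principal affine subspace, the convex hull of every path component of the relation is the whole subspace. Then every formal solution is homotopic, through formal solutions, to a genuine one.
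\end{enumerate}

Each statement also holds relative to a closed set near which, respectively, $\beta_0=d\gamma_0$, the homotopy $G_r$ is constant, or the formal solution is genuine.

\subsection{Slow vector fields}

\begin{lemma}\label{lem:slow}
Let $Q_0$ be a compact connected manifold with corners, of dimension $d\ge3$. Let a nowhere zero vector field be given on a collar of its boundary, transverse to each face. Any open ball outside the collar contains a compact domain $\Omega$ such that the field extends to a slow, nowhere zero field on $Q=Q_0\setminus\inte\Omega$, pointing into $\Omega$ along $\partial\Omega$.
\end{lemma}

\begin{proof}
Disjoint unions of balls and handlebodies realize every Euler characteristic and have connected complement. By the Poincar\'e--Hopf theorem we can choose $\Omega$ so that a nowhere zero extension exists.

The orbits that never leave $Q$ form a compact subset of its interior. Choose finitely many disjoint transverse discs whose interiors meet all these orbits, and insert a Wilson plug at each \cite{Wi}. On $S^1\times D^{d-2}\times[-1,1]$, with angle $\vartheta$ and height $z$, the plug is the field
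\[
a\,\partial_z+b\,\partial_\vartheta .
\]
The functions $a\ge0$ and $b$ are independent of $\vartheta$, with $a$ even and $b$ odd in $z$, and $(a,b)=(1,0)$ near the boundary. The function $a$ vanishes exactly on $E=S^1\times D'\times\{\pm\frac12\}$, for a smaller disc $D'$, and $b=\pm1$ near $E$. Orbits entering through $S^1\times D'$ are trapped, and the others leave opposite their entry point. We place each plug so that its trapped set contains the chosen disc.

By compactness, every sufficiently long segment of an original orbit meets one of the discs. A new orbit therefore crosses boundedly many plugs before it is trapped or leaves $Q$. Within a plug $z$ is monotone. So each orbit spends a uniformly bounded time outside any given neighbourhood of the sets $E$.

In a metric that is flat near $E$, the covariant derivative of the field vanishes on $E$. Gronwall's inequality then bounds the first derivative of the flow by $C_\eta e^{\eta|t|}$, for every $\eta>0$. The higher derivatives satisfy the same linear equation, with inhomogeneous terms polynomial in the lower ones, so they obey such bounds by induction.
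\end{proof}

\subsection{Transport equations near a thin set}

\begin{lemma}\label{lem:transport}
Let $v$ be a nowhere zero vector field, possibly defined up to sign. Let $\Sigma$ be the zero set of a section $\psi$ of a line bundle, and let $\Sigma_0\subset\Sigma$ be a compact set near which $\Sigma$ contains no arc of $v$. Let $\nabla_v$ be a covariant derivative along $v$ on a vector bundle.

There are $c_0>0$ and a linear operator $a\mapsto g$, defined on sections supported near $\Sigma_0$, such that $\nabla_vg=a$ on $\{|\psi|<c_0\}$. Everywhere $|\nabla_vg|\le C\sup|a|$. The operator is a finite sum of integrals along arcs of $v$, multiplied by cut-off functions. The arcs can be taken of length at most any given $\eta\le1$, and then $|g|\le C'\eta\sup|a|$, with $C'$ independent of $\eta$.
\end{lemma}

\begin{proof}
Each point of $\Sigma_0$ lies in a flow box of length at most $\eta$ whose final portion has closure disjoint from $\Sigma$. Cover $\Sigma_0$ by finitely many such boxes, and choose $c_0$ below the minimum of $|\psi|$ on their final portions.

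Decompose $a$ by a partition of unity. In each box, solve the equation with zero initial value and cut off the solution in the final portion. The sum of these solutions has the stated properties.
\end{proof}

\end{document}
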